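\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\la}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}

\title{The spectrum of isoparametric hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Laplace spectrum of a minimal isoparametric hypersurface in the sphere is known when the number $g$ of distinct principal curvatures is at most three. For $g=4$, where infinitely many examples are inhomogeneous, only parts of it have been found. We determine the whole spectrum, with multiplicities, of every hypersurface of OT-FKM type. We show that (i) it is given by the characteristic roots of explicit finite matrices, counted by one generating function, (ii) no cancellation occurs in this count if $m_1\le m_2$, and (iii) the spectrum of the focal submanifold $M_+$ has a closed form. Since all other isoparametric hypersurfaces are homogeneous, and so are covered by the Peter--Weyl theorem, this completes the computation for every $g$. The eigenvalues of the minimal ones are algebraic numbers, which in general cannot be expressed by radicals. The point of the proof is that the Laplacian lifts to a Koszul complex, where a symmetry appears that the hypersurface itself does not have.\footnote{{\it 2020 Mathematics Subject Classification:} Primary: 58J50. Secondary: 53C40, 53C42, 15A66.

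{\it Keywords:} isoparametric hypersurface, spectrum of the Laplacian, Clifford system, focal submanifold, Koszul complex}
\end{abstract}

\section{Introduction}
\label{sintro}

The eigenvalues of the Laplacian describe the pure tones of a vibrating manifold. The oldest examples are the spherical harmonics, which go back to the potential theory of the 18th century. A closed manifold whose spectrum can be written down is rare, and usually the computation rests on a transitive group of isometries.

Isoparametric hypersurfaces of the unit sphere, namely those with constant principal curvatures, lie on the border of homogeneity. The number $g$ of distinct principal curvatures is $1,2,3,4$ or $6$ \cite{Mu}. For $g=4$, Ozeki--Takeuchi \cite{OT} and Ferus--Karcher--M\"unzner \cite{FKM} construct infinitely many inhomogeneous examples from Clifford algebras. These hypersurfaces are said to be of {\em OT-FKM type}. By the classification (Fact 1 below), there are no other inhomogeneous ones.

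\smallskip\noindent
{\bf Problem} (\cite[Problem 2]{Ge}): {\em Determine the spectrum of the minimal isoparametric hypersurfaces in the sphere.}

\smallskip
For $g=1,2$ the answer is classical, and Solomon settles the case $g=3$ in \cite{S1}. For $g=4,6$, Mut\=o--Ohnita--Urakawa \cite{MOU}, Kotani \cite{Ko} and Mut\=o \cite{Mt} find the first eigenvalue in many cases, and Tang--Yan \cite{TY} prove that it always equals the dimension $n$. When $g=4$, Solomon shows that $2n$ is an eigenvalue \cite{S2}, and $3n$ is another one \cite{Ge}. Further estimates, also for the focal submanifolds, are given in \cite{TXY}. However, to our knowledge the full spectrum has not been computed for any inhomogeneous isoparametric hypersurface.

Let $P_0,\dots,P_m$, $m\ge1$, be symmetric matrices on $\R^{2l}$ with $P_iP_j+P_jP_i=2\delta_{ij}I$. Assume $m_2=l-m-1\ge1$, and put $w_i(x)=\langle P_ix,x\rangle$, $w=(w_0,\dots,w_m)$. The hypersurfaces of OT-FKM type and one of their focal submanifolds are
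$$
M_r=\{x\in S^{2l-1}\mid |w(x)|=\sin 2r\},\quad 0<r<\frac{\pi}4,\qquad M_+=\{x\in S^{2l-1}\mid w(x)=0\}.
$$
Throughout the paper we write
$$
s=\sin 2r,\quad c=\cos 2r,\quad a=m_2-1,\quad n=2l-2.
$$
The multiplicities of the principal curvatures are $(m_1,m_2)=(m,m_2)$, and $M_r$ is minimal when $s^2=m/(l-1)$.

Let $e_*,e_0,\dots,e_m$ be an orthonormal basis of $\R^{m+2}$, and consider
$$
G=\Spin(m+2)\supset K=\Spin(m+1)\supset K_0=\Spin(m),
$$
where $K$ fixes $e_*$, and $K_0$ fixes $e_*,e_0$. Let $J_i$ and $L_j$ be the infinitesimal rotations of unit speed in the planes $(e_i,e_*)$ and $(e_0,e_j)$, respectively. For irreducible complex representations $V_\mu$ of $G$ and $U_\tau$ of $K$, define two operators on $W(\mu,\tau)=\Hom_{K_0}(U_\tau,V_\mu)$ by
\begin{equation}
X\varphi=-2\sqrt{-1}\,J_0\circ\varphi,\qquad A\varphi=-\sum_{j=1}^mL_j\cdot(L_j\cdot\varphi),
\label{AX}
\end{equation}
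where $L\cdot\varphi=L\circ\varphi-\varphi\circ L$. For an integer $k\ge0$, put
\begin{equation}
T_k(\mu,\tau)=\frac4{s^2}A+\frac2s[A,X]+\frac1{c^2}\big(X^2-2s(k+a)X+k(k+2a)\big).
\label{T}
\end{equation}
Finally, make $\C^{2l}$ a $G$-module by letting $J_i$ act as $\frac{\sqrt{-1}}2P_i$. With $\chi_\mu$ the character of $V_\mu$, define integers $N_k(\mu)$ by
\begin{equation}
\sum_{k,\mu}N_k(\mu)\chi_\mu(\gamma)\,t^k=\frac{\det(1-t^2\gamma\mid\C^{m+2})}{\det(1-t\gamma\mid\C^{2l})},\qquad \gamma\in G.
\label{N}
\end{equation}

Our results are the following, where eigenvalues always mean those of $-\Delta$.

\begin{Th}
\label{tmain}
For every Clifford system as above and $0<r<\pi/4$:
\begin{enumerate}
\item[\textup{(i)}] The multiplicity of $\la$ in the spectrum of $M_r$ is the finite sum
\begin{equation}
\sum_{k,\mu,\tau}N_k(\mu)\,\dim U_\tau\cdot\mathrm{ord}_{z=\la}\det\big(z-T_k(\mu,\tau)\big).
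\label{main}
\end{equation}
\item[\textup{(ii)}] If $m\le m_2$, then all $N_k(\mu)\ge0$. Hence the eigenvalues of $M_r$ are exactly those of the matrices $T_k(\mu,\tau)$ with $N_k(\mu)\ne0$.
\item[\textup{(iii)}] The multiplicity of $\la$ in the spectrum of $M_+$ is $\sum N_k(\mu)\dim U_\tau$, summed over all $k,\mu$ and $U_\tau\subset V_\mu$ with
$$
\la=k(k+2a)+4\big(C_{m+2}(\mu)-C_{m+1}(\tau)\big).
$$
Here $\mu,\tau$ denote highest weights, and $C_d(\mu)=\sum_j\mu_j(\mu_j+d-2j)$.
\end{enumerate}
\end{Th}

The condition in (ii) fails only for the six pairs $(m_1,m_2)=(2,1)$, $(4,3)$, $(5,2)$, $(6,1)$, $(8,7)$, $(9,6)$ \cite{FKM}. Statements (i) and (iii) hold for these too.

The formula is effective. The matrices are explicit (Remark \ref{rexplicit}), and Lemma \ref{lfinite} bounds those which contribute below a given number. Note that $G$ does not act on $M_r$, and that the dimension of the orbits of $K$ does not grow with $l$.

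For a homogeneous hypersurface, a formula of the same kind follows from the Peter--Weyl theorem. This is classical, and we recall it in \S\ref{shom}. Together with Theorem \ref{tmain} it answers the Problem for all $g$, in the sense that the spectrum is given by explicit finite matrices. By (iii) below, one cannot replace the matrices by a formula in radicals.

\begin{Cor}
\label{cmain}
\begin{enumerate}
\item[\textup{(i)}] Every eigenfunction of a closed connected isoparametric hypersurface in the sphere is the restriction of a polynomial.
\item[\textup{(ii)}] If the hypersurface is minimal, all eigenvalues are algebraic numbers.
\item[\textup{(iii)}] The minimal one with $g=4$ in $S^5$ has eigenvalues which cannot be expressed by radicals.
\item[\textup{(iv)}] There are arbitrarily large families of pairwise non-isometric minimal isoparametric hypersurfaces of the same dimension with the same set of eigenvalues, when multiplicities are ignored.
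\end{enumerate}
\end{Cor}

In \S\ref{spre} we collect known facts. In \S\ref{slap} we express the Laplacian of $M_r$ on polynomials by an elementary computation. To diagonalize it we need representations of $G$, which we review in \S\ref{srep}. We prove (i) and (ii) of Theorem \ref{tmain} in \S\ref{shyp}, and (iii) in \S\ref{sfocal}. In \S\ref{shom} we treat the homogeneous case, and in \S\ref{sex} we give examples and finish the proof of Corollary \ref{cmain}.

\section{Preliminaries}
\label{spre}

\noindent
{\bf Fact 1.} A closed connected isoparametric hypersurface in the sphere is homogeneous or of OT-FKM type. This is due to Cartan for $g\le3$, and to \cite{DN}, \cite{Mi} for $g=6$. For $g=4$ the proof is completed in \cite{CCJ}, \cite{Chi}. A homogeneous one is a principal orbit of the isotropy representation of a symmetric space of rank two \cite{HL}. See \cite{CR} for an account.

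\smallskip\noindent
{\bf Fact 2} (\cite{FKM}). $M_r$ is the tube of radius $r$ around $M_+$. The latter is minimal in $S^{2l-1}$, has dimension $2l-m-2$, and has the orthonormal normal frame $P_0x,\dots,P_mx$. When $m\equiv0$ mod $4$, there are two irreducible Clifford modules, distinguished by $P_0\cdots P_m=\pm I$. For fixed $m\le m_2$, different values of $|\tr(P_0\cdots P_m)|$ give non-congruent families.

\smallskip\noindent
{\bf Fact 3} (\cite[Ch.~17, 18]{E}). Let $f_1,\dots,f_q$ be regular functions on a smooth complex affine variety $Y$, whose zero set has codimension $q$. Then their Koszul complex is exact in positive degrees, and its $H_0$ is $\C[Y]/(f_1,\dots,f_q)$. If the differentials of the $f_i$ are independent along the zero set, this ring is the coordinate ring of the zero set.

\smallskip
For $\xi\in\C^{m+1}$ we write $P_\xi=\sum\xi_iP_i$, so that $P_\xi^2=(\sum\xi_i^2)I$. We extend $\langle\,,\,\rangle$ and $|x|^2=\langle x,x\rangle$ complex bilinearly. The Clifford relations imply $\tr P_i=0$ and $\langle P_ix,P_jx\rangle=\delta_{ij}|x|^2$.

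Let $\cP$ be the ring of complex polynomial functions of $\xi\in S^m$. It is the coordinate ring of the complex quadric $S^m_\C$. On $\cP$ we use
$$
A=-\Delta_{S^m},\qquad \nabla_i=\langle\mathrm{grad}\,\xi_i,\mathrm{grad}\,\cdot\,\rangle,
$$
which satisfy
\begin{equation}
\nabla_i\xi_j=\delta_{ij}-\xi_i\xi_j,\qquad \sum_i\xi_i\nabla_i=0,\qquad [A,\xi_i]=m\xi_i-2\nabla_i.
\label{sphere}
\end{equation}

On $\C[x]$, $x\in\R^{2l}$, let $\Delta_x$ be the Euclidean Laplacian, $E$ the Euler field, and $X_i$ the derivative along the vector field $P_ix$. On $\cP\otimes\C[x]$ we put $X=\sum\xi_iX_i$. Then (\ref{sphere}) gives
\begin{equation}
[A,X]=mX-2D,\qquad D=\sum_i\nabla_iX_i.
\label{D}
\end{equation}
We will see in \S\ref{srep} that $A$ and $X$ agree with (\ref{AX}).

\section{The Laplacian on polynomials}
\label{slap}

Put $M=M_r$, and define $\xi:M\to S^m$ by $\xi=w/s$. The unit normal of $M$ in the sphere is $\nu=(P_\xi x-sx)/c$. With $h=\mathrm{div}_M\nu$, every function $u$ on $\R^{2l}$ satisfies on $M$
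\begin{equation}
\Delta_Mu=\Delta_xu-\mathrm{Hess}\,u(x,x)-\mathrm{Hess}\,u(\nu,\nu)-n\,du(x)-h\,du(\nu).
\label{restr}
\end{equation}

\begin{Lem}
\label{lxi}
We have $h=2mc/s-2m_2s/c$, and for $\phi\in\cP$,
$$
\mathrm{grad}_M(\phi\circ\xi)=\frac2s\sum_i(\nabla_i\phi)P_ix,\qquad -\Delta_M(\phi\circ\xi)=\frac4{s^2}(A\phi)\circ\xi .
$$
\end{Lem}

\begin{proof}
Since $\langle P_ix,x\rangle=s\xi_i$, $\langle P_ix,\nu\rangle=c\xi_i$ and $sx+c\nu=P_\xi x$, we get
$$
\mathrm{grad}_M\xi_i=\frac2s(P_i-\xi_iP_\xi)x,\qquad
\langle\mathrm{grad}_M\xi_i,\mathrm{grad}_M\xi_j\rangle=\frac4{s^2}(\delta_{ij}-\xi_i\xi_j).
$$
From $P_\xi P_iP_\xi=2\xi_iP_\xi-P_i$ follows $\langle P_i\nu,\nu\rangle=-s\xi_i$. Hence (\ref{restr}) for $u=w_i$ reads
$$
\Delta_M\xi_i=-\frac2s(ns+hc)\xi_i.
$$
As $\sum\xi_i^2=1$, the factor $\frac2s(ns+hc)$ equals $\sum|\mathrm{grad}_M\xi_i|^2=4m/s^2$. This gives $h$, because $n=2m+2m_2$. The remaining statements follow by the chain rule.
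\end{proof}

Let $\rho:\cP\otimes\C[x]\to C^\infty(M)$ be the substitution $\xi=w(x)/s$. Its image consists of the polynomial functions on $M$. Define
\begin{equation}
\cL_0=\frac4{s^2}A+\frac2s[A,X]+\frac1{c^2}\big(X^2-2s(E+a)X+E(E+2a)\big),\qquad \cL=\cL_0-\Delta_x.
\label{L}
\end{equation}

\begin{Prop}
\label{plap}
We have $-\Delta_M\circ\rho=\rho\circ\cL$.
\end{Prop}

\begin{proof}
Let $u\in\C[x]$ be homogeneous of degree $k$. Then
$$
\mathrm{Hess}\,u(P_\xi x,P_\xi x)=(X^2-k)u,\qquad \mathrm{Hess}\,u(P_\xi x,x)=(k-1)Xu,
$$
and (\ref{restr}) becomes
\begin{align*}
-\Delta_Mu=&-\Delta_xu+k(k-1+n)u+\frac hc(X-sk)u\\
&+\frac1{c^2}\big(X^2-k-2s(k-1)X+s^2k(k-1)\big)u.
\end{align*}
Inserting $h/c=2m/s-2m_2s/c^2$, we obtain
$$
-\Delta_Mu=-\Delta_xu+\frac{2m}sXu+\frac1{c^2}\big(X^2-2s(k+a)X+k(k+2a)\big)u.
$$
By Lemma \ref{lxi},
$$
-\Delta_M(\phi u)=\frac4{s^2}A(\phi u)-\frac4sD(\phi u)-\phi\,\Delta_Mu.
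$$
Finally $\frac{2m}sX-\frac4sD=\frac2s[A,X]$ by (\ref{D}).
\end{proof}

\begin{Rem}
We give $\xi$ the degree $0$, although it is quadratic on $M$. Then $\cL_0$ preserves the degree and $\Delta_x$ lowers it, so that $\cL$ is triangular. With the usual degree of polynomials on $M$, this would not be visible.
\end{Rem}

\section{Review of the representations of $\Spin(m+2)$}
\label{srep}

For the standard facts used here, see \cite{GW}. On a finite-dimensional unitary $G$-module $V$, define the Hermitian operators
$$
X_i=-2\sqrt{-1}\,J_i,\qquad i=0,\dots,m.
$$
The $J_i$ generate the Lie algebra of $G$. The matrices $\sqrt{-1}P_i$ anticommute and have square $-I$, so they define a representation of the even Clifford algebra of $\R^{m+2}$. This is the $G$-module $\C^{2l}$ of \S\ref{sintro}. It is a sum of spin representations, and $X_i=P_i$ on it.

The derivation $X_i$ of \S\ref{spre} sends the linear function $\langle b,x\rangle$ to $\langle P_ib,x\rangle$. Thus the two meanings of $X_i$ agree on $\C[x]=\Sym(\C^{2l})$. The subgroup $K$ acts through orthogonal transformations of $\R^{2l}$, and commutes with $\Delta_x$. Moreover,
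\begin{equation}
X_i|x|^2=2w_i,\qquad X_iw_j=2\delta_{ij}|x|^2,
\label{vector}
\end{equation}
which means that $|x|^2,w_0,\dots,w_m$ span a copy of the vector representation $\C^{m+2}$.

Regard $\cP\otimes V$ as a space of $V$-valued functions on $S^m=K/K_0$, with the action $(\gamma F)(\xi)=\gamma F(\gamma^{-1}\xi)$ of $K$. The operators $A$ and $X=\sum\xi_iX_i$ commute with this action. Hence so does the operator $T_k$ given by the right hand side of (\ref{T}).

\begin{Lem}
\label{lfrob}
We have $\cP\otimes V_\mu=\bigoplus_\tau W(\mu,\tau)\otimes U_\tau$, and $A,X$ act on $W(\mu,\tau)$ by \textup{(\ref{AX})}. In particular, $T_k$ acts by $T_k(\mu,\tau)$.
\end{Lem}

\begin{proof}
The decomposition is the Frobenius reciprocity, under which $\varphi\otimes u$ corresponds to the function $F(\gamma e_0)=\gamma\varphi(\gamma^{-1}u)$. By equivariance, it suffices to evaluate at $e_0$. There we have $XF=X_0\varphi(u)$, and
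$$
-AF=\sum_{j=1}^m\frac{d^2}{dt^2}\Big|_{t=0}F(\exp(tL_j)e_0)=\sum_{j=1}^m\big(L_j\cdot(L_j\cdot\varphi)\big)(u).\qedhere
$$
\end{proof}

\begin{Lem}
\label{lfinite}
Let $\alpha$ be the least eigenvalue of $A$ on $W(\mu,\tau)$. Every eigenvalue $\la$ of $T_k(\mu,\tau)$ satisfies
$$
\mathrm{Re}\,\la\ge\frac{4\alpha}{s^2}+(k+a)^2-\frac{a^2}{c^2}.
$$
Thus if only finitely many $\mu$ are allowed for each $k$, a given $\la$ occurs for only finitely many $(k,\mu,\tau)$.
\end{Lem}

\begin{proof}
Completing the square, we have
$$
T_k=\frac4{s^2}A+\frac2s[A,X]+\frac1{c^2}\big(X-s(k+a)\big)^2+(k+a)^2-\frac{a^2}{c^2}.
$$
Since $A$ and $X$ are Hermitian, $[A,X]$ is skew-Hermitian, and the inequality follows. It bounds $k$ and $\alpha$ in terms of $\la$. A bound on $\alpha$ bounds the degree of the spherical harmonics whose tensor product with $V_\mu$ contains $U_\tau$, and this leaves finitely many $\tau$.
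\end{proof}

\begin{Rem}
\label{rexplicit}
The Gelfand--Tsetlin bases for $G\supset K\supset K_0\supset\cdots$ give a basis of $W(\mu,\tau)$, and the entries of $J_0$ and $L_j$ by closed formulas \cite{Mo}. These entries are algebraic numbers. The matrices $A$ and $X$ depend neither on $l$ nor on $r$.

By Weyl's character formula, $N_k(\mu)$ is the coefficient of $t^ke^\mu$ in the product of the right hand side of (\ref{N}) with $\prod_\beta(1-e^{-\beta})$, where $\beta$ runs over the positive roots of $G$. For each $k$, it vanishes for all but finitely many $\mu$.
\end{Rem}

\section{The hypersurface $M_r$: (i) and (ii)}
\label{shyp}

\subsection{Strategy}

Proposition \ref{plap} shows that all eigenvalues of $M$ are among those of the $T_k(\mu,\tau)$. However, $\rho$ has a large kernel, which we must remove. We resolve the ring of polynomial functions on $M$ by a Koszul complex, lift $\cL$ to it, and take the Euler characteristic of each generalized eigenspace. Counting functions on a variety of spinors by means of a resolution is familiar from the theory of pure spinors \cite{BN}. What we need in addition is the lift of the Laplacian (Proposition \ref{pcomm}).

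\subsection{The resolution}

\begin{Lem}
\label{lvariety}
The differentials of $|x|^2-1$ and $w_i-s\xi_i$, $0\le i\le m$, are independent along their zero set $Z\subset S^m_\C\times\C^{2l}$. These functions generate the kernel of $\rho$. The same holds for $|x|^2-1$ and $w_i$ on $\C^{2l}$, their zero set $Z_+$, and the restriction to $M_+$.
\end{Lem}

\begin{proof}
Along $Z$, the Gram matrix of $x,P_0x,\dots,P_mx$ has determinant $1-s^2\ne0$. Along $Z_+$ it is the identity. This proves the independence, and $Z$, $Z_+$ are smooth.

Next we show that $Z_+$ is connected. Write $x=u+v$ with $P_0u=u$ and $P_0v=-v$. The equations of $Z_+$ are
$$
|u|^2=|v|^2=\tfrac12,\qquad \langle P_iu,v\rangle=0,\quad i=1,\dots,m.
$$
The projection to $u$ is a submersion onto a connected complex quadric. As the $P_iu$ are orthogonal and non-isotropic, each fiber is a smooth affine quadric of dimension $l-m-1\ge1$, which is connected. Hence $Z_+$ is connected.

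The map $(\xi,y)\mapsto(\xi,\cos r\,y+\sin r\,P_\xi y)$ is an isomorphism $S^m_\C\times Z_+\to Z$, with inverse $y=(\cos r\,x-\sin r\,P_\xi x)/c$. So $Z$ is connected as well.

Now $M\subset Z$ and $M_+\subset Z_+$ are totally real submanifolds of maximal dimension. A polynomial vanishing on one of them therefore vanishes on $Z$ or $Z_+$, and Fact 3 finishes the proof.
\end{proof}

Let $\Lambda=\bigoplus\Lambda^p$ be the exterior algebra on $\theta_*,\theta_0,\dots,\theta_m$, and let $\pa_*,\pa_0,\dots,\pa_m$ be the dual odd derivations. Put
$$
\cK^p=\cP\otimes\C[x]\otimes\Lambda^p,\qquad \pa_\xi=\sum_i\xi_i\pa_i,
$$
$$
\delta=|x|^2\pa_*+\sum_iw_i\pa_i,\qquad \iota=\pa_*+s\pa_\xi,\qquad d=\delta-\iota.
$$
By Lemma \ref{lvariety} and Fact 3, the sequence
\begin{equation}
0\to\cK^{m+2}\xrightarrow{d}\cdots\xrightarrow{d}\cK^0\xrightarrow{\rho}\{\text{polynomial functions on }M\}\to0
\label{resol}
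\end{equation}
is exact.

\subsection{Lift of the Laplacian}

We extend $E$ and $X_i$ to even derivations of $\C[x]\otimes\Lambda$, imitating (\ref{vector}):
$$
E\theta_*=2\theta_*,\quad E\theta_i=2\theta_i,\qquad X_i\theta_*=2\theta_i,\quad X_i\theta_j=2\delta_{ij}\theta_*.
$$
Then $\Lambda^1$ is the vector representation of $G$, and has degree $2$. The operators $E$ and $X_i$ commute with $\delta$, and
\begin{equation}
[E,\pa_*]=-2\pa_*,\quad [E,\pa_i]=-2\pa_i,\quad [X_i,\pa_*]=-2\pa_i,\quad [X_i,\pa_j]=-2\delta_{ij}\pa_*.
\label{comm}
\end{equation}
We define $X$, $D$, $\cL_0$ and $\cL$ on each $\cK^p$ by the same formulas as before.

\begin{Lem}
\label{ldelta}
We have $[\Delta_x,\delta]=B$, where $B=4(E+l)\pa_*+4\sum_iX_i\pa_i$.
\end{Lem}

\begin{proof}
Since $\Delta_x|x|^2=4l$ and $\Delta_xw_i=0$, the formula holds if $E$ and $X_i$ act only on $\C[x]$. Their parts acting on $\Lambda$ are $2(\theta_*\pa_*+\sum\theta_i\pa_i)$ and $2(\theta_i\pa_*+\theta_*\pa_i)$. These contribute
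$$
8\sum_i\theta_i(\pa_i\pa_*+\pa_*\pa_i)=0
$$
to $B$.
\end{proof}

\begin{Prop}
\label{pcomm}
The operator $\cL$ commutes with $d$.
\end{Prop}

\begin{proof}
Since $[\cL_0,\delta]=0$ and $[\Delta_x,\iota]=0$, it suffices to show $[\cL_0,\iota]=-B$. We compute the three terms of (\ref{L}) separately. From (\ref{comm}) we have
$$
[X,\pa_*]=-2\pa_\xi,\qquad [X,\pa_\xi]=-2\pa_*.
$$

As $[A,\pa_*]=0$, the first term gives
\begin{equation}
\frac4{s^2}[A,\iota]=\frac4s[A,\pa_\xi].
\label{t1}
\end{equation}

For the second term, note that $[[A,X],\pa_*]=[A,[X,\pa_*]]=-2[A,\pa_\xi]$. By (\ref{sphere}) and (\ref{comm}),
$$
[D,\pa_\xi]=\sum_{i,j}(\delta_{ij}-\xi_i\xi_j)X_i\pa_j-2\sum_i\xi_i\nabla_i\pa_*=\sum_iX_i\pa_i-X\pa_\xi.
$$
Using (\ref{D}), we obtain
\begin{equation}
\frac2s[[A,X],\iota]=-\frac4s[A,\pa_\xi]-4m\pa_*-4\sum_iX_i\pa_i+4X\pa_\xi.
\label{t2}
\end{equation}

For the third term, put
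$$
Q(E,X)=X^2-2s(E+a)X+E(E+2a),\qquad \pa_\pm=\pa_*\pm\pa_\xi.
$$
Then $\iota=\frac{1+s}2\pa_++\frac{1-s}2\pa_-$ and $\pa_\pm Q(E,X)=Q(E+2,X\pm2)\pa_\pm$, where
$$
Q(E+2,X\pm2)-Q(E,X)=4(1\mp s)(E\pm X+a+2).
$$
Since $c^2=(1+s)(1-s)$, it follows that
\begin{equation}
\frac1{c^2}[Q,\iota]=-2\sum_\pm(E\pm X+a+2)\pa_\pm=-4(E+a+2)\pa_*-4X\pa_\xi.
\label{t3}
\end{equation}
Because $a+2+m=l$, the sum of (\ref{t1}), (\ref{t2}) and (\ref{t3}) is $-B$.
\end{proof}

\noindent
{\em Proof of Theorem \ref{tmain} (i):}
The part of degree $k$ of $\cK^p$ is $\cP\otimes V_k^p$, where
$$
V_k^p=\Sym^{k-2p}(\C^{2l})\otimes\Lambda^p(\C^{m+2}),
$$
and $\cL_0$ acts on it as $T_k$. The operator $\cL$ commutes with $K$ and does not raise the degree. For each $\tau$ and $k$, the $\tau$-isotypic elements of degree at most $k$ form a finite-dimensional $\cL$-invariant space. Hence $\cK^p$ is the direct sum of the generalized eigenspaces $\cK^p(\la)$ of $\cL$.

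As $\cL-\cL_0$ lowers the degree, Lemma \ref{lfrob} gives
\begin{equation}
\dim\cK^p(\la)=\sum_{k,\mu,\tau}[V_k^p:V_\mu]\,\dim U_\tau\cdot\mathrm{ord}_{z=\la}\det\big(z-T_k(\mu,\tau)\big),
\label{count}
\end{equation}
where $[V_k^p:V_\mu]$ is the multiplicity of $V_\mu$ in $V_k^p$. This is finite by Lemma \ref{lfinite}.

By Propositions \ref{plap} and \ref{pcomm}, the exact sequence (\ref{resol}) splits into exact sequences, one for each $\la$. Thus the polynomial functions on $M$ are the direct sum of generalized eigenspaces of $-\Delta_M$, of dimension $\sum_p(-1)^p\dim\cK^p(\la)$. These are genuine eigenspaces, as $\Delta_M$ is symmetric. They are mutually orthogonal and their sum is dense in $L^2(M)$, so they are the full eigenspaces of $-\Delta_M$.

Finally, expanding (\ref{N}) shows that $\sum_p(-1)^p[V_k^p:V_\mu]=N_k(\mu)$. The alternating sum of (\ref{count}) is therefore (\ref{main}).
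\hfill$\Box$

\medskip\noindent
{\em Proof of Theorem \ref{tmain} (ii):}
Let $Z_0\subset\C^{2l}$ be the zero set of $|x|^2,w_0,\dots,w_m$. We claim that $Z_0$ has codimension $m+2$. This is clear at the points where $x,P_0x,\dots,P_mx$ are independent.

At any other point $x\ne0$, we have $P_\beta x=\beta_*x$ for some $[\beta_*:\beta]$ on the $m$-dimensional projective quadric $\beta_*^2=\sum\beta_i^2$.

If $\beta_*\ne0$, the eigenspace of $P_\beta$ has dimension $l$, since $\tr P_\beta=0$. The form $|x|^2$ is non-degenerate on it, so it meets $Z_0$ in dimension at most $l-1$.

If $\beta_*=0$, then $[\beta]$ varies in dimension $m-1$. Here $P_\beta^2=0$, and $P_\beta P_{\beta'}+P_{\beta'}P_\beta=I$ for a suitable $\beta'$. Thus the kernel of $P_\beta$ equals its image and has dimension $l$.

In both cases these points of $Z_0$ lie in a set of dimension at most $l+m-1$. As $m\le m_2$ means $l+m-1\le2l-m-2$, the claim follows.

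By Fact 3, the complex $(\C[x]\otimes\Lambda,\delta)$ is exact in positive degrees, and it is graded and $G$-equivariant. Hence
\begin{equation}
N_k(\mu)=\Big[\big(\C[x]/(|x|^2,w_0,\dots,w_m)\big)_k:V_\mu\Big]\ge0.
\label{positive}
\end{equation}
\hfill$\Box$

\section{The focal submanifold $M_+$: (iii)}
\label{sfocal}

\noindent
{\em Proof of Theorem \ref{tmain} (iii):}
Let $u$ be homogeneous of degree $k$. By Fact 2 and $\mathrm{Hess}\,u(P_ix,P_ix)=(X_i^2-k)u$, we have on $M_+$
$$
-\Delta_{M_+}u=-\Delta_xu+k(k-1)u+\sum_i(X_i^2-k)u+(2l-m-2)ku.
$$
Thus $-\Delta_{M_+}$ is induced by
$$
\cL_+=E(E+2a)+\sum_iX_i^2-\Delta_x.
$$

By Lemma \ref{lvariety} and Fact 3, $(\C[x]\otimes\Lambda,\delta-\pa_*)$ resolves the polynomial functions on $M_+$. From (\ref{comm}) we get
\begin{align*}
[E(E+2a),\pa_*]&=-4(E+a+1)\pa_*,\\
\Big[\sum_iX_i^2,\pa_*\Big]&=-4\sum_iX_i\pa_i-4(m+1)\pa_*.
\end{align*}
The sum of these is $-B$. Hence $\cL_+$ commutes with $\delta-\pa_*$ by Lemma \ref{ldelta}.

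Now $\sum X_i^2=-4\sum J_i^2$ is non-negative, and is four times the difference of the Casimir operators of $G$ and $K$. Each $U_\tau$ occurs at most once in $V_\mu$, and $\sum X_i^2$ acts on it by $4(C_{m+2}(\mu)-C_{m+1}(\tau))$. Since the eigenvalues in degree $k$ are at least $k(k+2a)$, all generalized eigenspaces are finite-dimensional. We conclude by taking Euler characteristics as in the proof of (i).
\hfill$\Box$

\begin{Rem}
\label{rindex}
Let $m\equiv0$ mod $4$. Then $\C^{2l}=p\,\Sigma_+\oplus q\,\Sigma_-$, where $\Sigma_\pm$ are the half-spin representations of $G$. They have dimension $2^{m/2}$ and are dual to each other, and $|\tr(P_0\cdots P_m)|=2^{m/2}|p-q|$.

Consider the value $4m_2$ in (iii). The degree $1$ gives only $2m_2+m$, which differs from $4m_2$ because $m_2$ is odd. The degrees $k\ge3$ give at least $6m_2+3$. In degree $2$, the value $4m_2$ comes exactly from the $G$-invariant vectors. So its multiplicity is $pq$. Therefore, for given $m$ and $l$, the spectrum of $M_+$ determines $|\tr(P_0\cdots P_m)|$.
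\end{Rem}

\section{The homogeneous case}
\label{shom}

By Fact 1, only homogeneous hypersurfaces remain. Those not covered by Theorem \ref{tmain} or \cite{S1}, apart from $g\le2$, are the four families with $(g,m_1,m_2)=(4,2,2)$, $(4,4,5)$, $(6,1,1)$, $(6,2,2)$. For completeness we recall the classical method \cite{MOU}.

Let $\mathfrak h+\mathfrak p$ be the Cartan decomposition of a non-compact symmetric pair of rank two, with the inner product given by the Killing form. Let $M=Hx_0\subset\mathfrak p$ be the orbit of a regular unit vector, with stabilizer $H_0$. Write $\mathfrak h=\mathfrak h_0+\sum_\beta\mathfrak h_\beta$, where $\beta$ runs over the positive restricted roots. Choose orthonormal bases $\{Y_{\beta,j}\}$ of the $\mathfrak h_\beta$.

\begin{Prop}
\label{phom}
The spectrum of $M$ is the union, over the irreducible representations $U$ of $H$, of $\dim U$ copies of the spectrum of
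\begin{equation}
-\sum_\beta\frac1{\beta(x_0)^2}\sum_jY_{\beta,j}^2
\label{PW}
\end{equation}
acting on the $H_0$-fixed vectors of $U$.
\end{Prop}

\begin{proof}
The vectors $[Y_{\beta,j},x_0]/\beta(x_0)$ form an orthonormal basis of $T_{x_0}M$. As $H$ is compact, $-\Delta_M$ lifts to the left invariant operator (\ref{PW}) on the right $H_0$-invariant functions on $H$. Apply the Peter--Weyl theorem.
\end{proof}

\noindent
{\em Proof of Corollary \ref{cmain} (i) and (ii):}
For the OT-FKM type, (i) is shown in the proof of Theorem \ref{tmain} (i). In the minimal case, $s^2=m/(l-1)$ is rational. So $T_k(\mu,\tau)$ has algebraic entries, and (ii) follows.

In the homogeneous case, the polynomial functions are dense and $H$-invariant. Hence they contain every isotypic component of $L^2(M)$, as these are finite-dimensional, and (i) follows.

For $g\le2$, (ii) is clear. For $g\ge3$, the symmetric pair and the representations of $H$ are defined over the algebraic numbers. The minimal orbit has distance $\theta$ from a focal submanifold, where $\cot^2(g\theta/2)=m_2/m_1$ \cite{CR}. So each $\beta(x_0)$ is algebraic, and so are the eigenvalues of (\ref{PW}).
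\hfill$\Box$

\section{Examples}
\label{sex}

In this section $M_r$ is minimal and $m\le m_2$, so that $s^2=2m/n$ and $c^2=2m_2/n$. Put $\alpha_j=j(j+m-1)$.

\begin{Ex}[$k=0$]
Here $V_\mu$ is trivial and $T_0=4A/s^2$. We obtain the eigenvalues $2n\alpha_j/m$, $j\ge0$. The case $j=1$ is Solomon's eigenvalue $2n$.
\end{Ex}

\begin{Ex}[$k=1$]
Here the module is $\C^{2l}$, and $X^2=1$. Let $\mathcal M_j$ be the space of $\C^{2l}$-valued homogeneous polynomials of degree $j$ in $\xi$ which are killed by $\sum P_i\,\pa/\pa\xi_i$. It has dimension $2l\binom{j+m-1}j$, and by the Fischer decomposition \cite{DSS},
$$
\cP\otimes\C^{2l}=\bigoplus_{j\ge0}(\mathcal M_j\oplus X\mathcal M_j),
$$
where $A=\alpha_j$ on $\mathcal M_j$ and $A=\alpha_{j+1}$ on $X\mathcal M_j$. On the span of $F$ and $XF$, $F\in\mathcal M_j$, the operator $T_1$ is
$$
\begin{pmatrix}
\frac{2n}m\alpha_j+n&-sn-\frac2s(2j+m)\\[3pt]
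-sn+\frac2s(2j+m)&\frac{2n}m\alpha_{j+1}+n
\end{pmatrix}.
$$
This gives the two series
$$
2n+\frac{2n}mj(j+m)\pm\sqrt{n^2+\frac{8nm_2}{m^2}j(j+m)},\qquad j\ge0,
$$
and each term contributes $2l\binom{j+m-1}j$ to the multiplicity. For $j=0$ we recover $n$ and $3n$. For the inhomogeneous hypersurface in $S^{15}$ with $(m_1,m_2)=(3,4)$, the case $j=1$ gives $(196\pm2\sqrt{889})/3$.
\end{Ex}

\noindent
{\em Proof of Corollary \ref{cmain} (iii):}
Take $m=1$ and $l=3$, so that $a=0$ and $s^2=c^2=1/2$. Let $k=4$, let $V_\mu$ be the $5$-dimensional representation of $\Spin(3)$, and let $\tau$ be a character of weight $2$.

The largest weight in degree $4$ is $2$. Hence $N_4(\mu)$ is the coefficient of $t^4$ in $(1-t^2)/(1-t)^3$, which is $9$. By Theorem \ref{tmain} (ii), all eigenvalues of $T=T_4(\mu,\tau)$ belong to the spectrum.

We have $W(\mu,\tau)\cong V_\mu$. In a weight basis for $K$, $A=\mathrm{diag}(0,1,4,9,16)$, and $X$ is the symmetric tridiagonal matrix with zero diagonal and off-diagonal entries $2,\sqrt6,\sqrt6,2$. Then
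$$
T=8A+2\sqrt2\,[A,X]+2X^2-8\sqrt2\,X+32.
$$
Conjugating by $\mathrm{diag}(1,\sqrt2,\sqrt6,\sqrt2,1)$, we transform $(T-112)/4$ into
$$
\begin{pmatrix}
-18&-10&6&0&0\\
-3&-13&-21&3&0\\
1&-1&-6&-9&1\\
0&3&3&3&-11\\
0&0&6&6&14
\end{pmatrix},
$$
whose characteristic polynomial is
$$
f(y)=y^5+20y^4-146y^3-2604y^2+3888y+21600.
$$
It changes sign in each of the open intervals $(-21,-20)$, $(-12,-11)$, $(-3,-2)$, $(3,4)$, $(10,11)$. So it has no rational root. Its factorizations into irreducible polynomials modulo $5$ and $11$ are
\begin{align*}
f&\equiv y\,(y^4-y^2+y+3)\pmod 5,\\
f&\equiv(y-1)(y+4)(y^3+6y^2+5y+1)\pmod{11}.
\end{align*}
The first one shows that $f$ is irreducible over $\mathbb Q$. By Dedekind's theorem, its Galois group contains a $4$-cycle and a $3$-cycle, and so it is the symmetric group of degree $5$. Thus none of the five eigenvalues $112+4y$, $f(y)=0$, can be expressed by radicals.
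\hfill$\Box$

\medskip\noindent
{\em Proof of Corollary \ref{cmain} (iv):}
Fix $m\equiv0$ mod $4$ and a large $l$, and consider the Clifford systems with $p,q\ge2^{m/2+2}$ in the notation of Remark \ref{rindex}. Let $Y$ be the sum of $2^{m/2}$ copies of each of the two irreducible real Clifford modules. Each of these modules complexifies to one or two copies of $\Sigma_+$ or $\Sigma_-$. Hence $\R^{2l}$ contains $Y\oplus Y$ as an orthogonal summand.

The quadrics $|x|^2$ and $w_i$ vanish on the subspace $\{(y,\sqrt{-1}\,y)\mid y\in Y_\C\}$, which is invariant under all $P_i$. Restricting to it, we see from (\ref{positive}) that
$$
[\Sym^k(Y_\C):V_\mu]\le N_k(\mu)\le[\Sym^k(\C^{2l}):V_\mu].
$$
By Cauchy's formula \cite{GW}, the set of irreducible constituents of $\Sym^k(p'\Sigma_+\oplus q'\Sigma_-)$ is the same for all $p',q'\ge\dim\Sigma_\pm$. Thus the set of $(k,\mu)$ with $N_k(\mu)\ne0$ does not depend on $(p,q)$. Neither do the matrices $T_k(\mu,\tau)$. By Theorem \ref{tmain} (ii), the minimal hypersurfaces have the same set of eigenvalues.

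For different values of $|p-q|$ they are not congruent (Fact 2). Since their shape operators have rank at least $3$, they are not isometric by the Beez--Killing rigidity theorem. The number of such values tends to infinity with $l$.
\hfill$\Box$

\section{Problems}
\label{sproblem}

We close with three questions.

\smallskip\noindent
{\bf Problem 1.} {\em Are two minimal isoparametric hypersurfaces with the same spectrum, counted with multiplicities, congruent?}

Multiplicities are indispensable by Corollary \ref{cmain} (iv). Remark \ref{rindex} suggests an affirmative answer.

\smallskip\noindent
{\bf Problem 2.} {\em Which eigenvalues of a minimal isoparametric hypersurface with $g=4$ are rational?}

By Theorem \ref{tmain} (ii), for $m\le m_2$ this is a question on the matrices (\ref{T}) alone.

\smallskip\noindent
{\bf Problem 3.} {\em If all eigenfunctions of a closed embedded minimal hypersurface in the sphere are polynomials, is it isoparametric?}

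This would be a converse of Corollary \ref{cmain} (i).

\end{document}
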